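# The André–Oort conjecture for Drinfeld modular varieties and their products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Breuer's André–Oort conjecture for Drinfeld modular varieties, including the case of inseparable reflex fields left open by Hubschmid. We prove it for arbitrary products of such varieties, in every rank and characteristic. We also bound the total degree of the maximal special subvarieties of a given variety, effectively and polynomially. The proof combines the Ullmo–Yafaev approach to degrees of Galois orbits with a new criterion for a subvariety to be special, obtained from Newton polygons at the boundary.

## 1. Introduction

### 1.1. Previous results

Breuer [Br3] conjectured that an irreducible subvariety of a Drinfeld modular variety is special if and only if it contains a Zariski dense set of CM points. Write $r$ for the rank and $p$ for the characteristic. To my knowledge, the best previous results are the following.

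* Breuer [Br3] proved the conjecture for curves, and hence for $r\le3$. He also proved it for sets of CM points with prescribed behaviour at a fixed prime.
* Hubschmid [Hu] proved it for CM points whose reflex fields are separable over the base field, and hence when $p\nmid r$. His introduction explains why the method fails in the inseparable case.
* For products, the statement was known for Drinfeld modular *curves* in *odd* characteristic [Br1, Br2], with effective bounds for curves in such products. Binyamini, Novikov and Saettone [BNS1, BNS2] recently reproved this case by point counting.

Thus the conjecture was open whenever $p\mid r$ and $r\ge4$. The product problem was open in higher rank, and in characteristic $2$ already for modular curves.

### 1.2. Special subvarieties

Let $A=\mathbb F_q[t]$ and $F=\mathbb F_q(t)$, and let $k$ be the algebraic closure of $F$ in $\mathbb C_\infty$. All Drinfeld modules have generic characteristic, apart from reductions to finite fields. A Drinfeld module for any coefficient ring $A_0$ becomes an $A$-module, with the same homomorphisms, once a nonconstant $t\in A_0$ is chosen. So it suffices to give definitions for $A$-modules.

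Let $\varphi$ have rank $r$ over an algebraically closed field containing $k$. The constant terms of its endomorphisms generate its *reflex field* $E=E(\varphi)\subset k$, which has a single place above $\infty$. Let $A_E$ be the integral closure of $A$ in $E$. Then $\varphi$ is isogenous to a Drinfeld $A_E$-module $\psi$ of rank
$$s(\varphi)=r/[E:F].$$
The module $\varphi$ is *CM* if $s(\varphi)=1$. A tuple is CM if all its entries are.

For $m\in\mathbb Z$, raising the coefficients of $\psi$ to the power $p^m$ gives a Drinfeld $A_E^{p^m}$-module $\psi^{(m)}$. Call $\varphi'$ *related* to $\varphi$ if, for some $m$, we have $E(\varphi')=E^{p^m}$ and $\varphi'$ is isogenous to $\psi^{(m)}$. This is an equivalence relation, and it preserves $s$. For a tuple $x=(\varphi_1,\dots,\varphi_n)$ put
$$\varepsilon(x)=\sum_{\text{classes of related entries}}(s-1).$$

Related modules have fields of moduli with the same algebraic closure, and $A_E$-modules of rank $s$ have $s-1$ moduli. So if $Y$ is an irreducible $k$-subvariety of a product of Drinfeld modular varieties, with geometric generic point $x$, then $\dim Y\le\varepsilon(x)$.

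**Definition.** $Y$ is *special* if $\dim Y=\varepsilon(x)$.

The special points are the CM points. For one factor, the definition says that $Y$ is a component of a Hecke translate of a moduli space of $A_E$-modules, as in [Br3, Hu]. For products of modular curves it gives the usual subvarieties defined by isogenies and CM coordinates.

In general the Frobenius twists are needed. The pairs
$$\varphi_t=t+z^q\tau+\tau^2,\qquad \varphi'_t=(t^{1/q}+z\tau+\tau^2)^q,$$
with the power taken in the twisted polynomial ring, form a curve with infinitely many CM points. The two modules have ranks $2$ and $2q$, so they are never isogenous.

### 1.3. New results

**Theorem A.** *Let $S$ be a finite product of Drinfeld modular varieties, of arbitrary ranks and levels, for an arbitrary coefficient ring $A_0$. An irreducible closed subvariety of $S_{\mathbb C_\infty}$ contains a Zariski dense set of CM points if and only if it is special.*

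The case of one factor is Breuer's conjecture.

For the quantitative version, let $M_r=\mathbb A^{r-1}$ parametrise the *normalised* modules
$$\varphi_t=t+g_1\tau+\dots+g_{r-1}\tau^{r-1}+\tau^r .$$
The coarse moduli space $\overline M_r$ is the quotient of $M_r$ by the group of $(q^r-1)$-th roots of unity. Put $M=M_{r_1}\times\dots\times M_{r_n}$. For an irreducible closed $Z\subset M_k$, let $\deg Z$ be its degree in this affine space. The *degree of its Galois orbit* is
$$\delta(Z)=\deg Z\cdot\#\{\sigma Z:\sigma\in\operatorname{Aut}(k/F)\}.$$

**Theorem B.** *There is an effectively computable $c=c(q,r_1,\dots,r_n)$ with the following property. Every irreducible closed $Z\subset M_k$ has finitely many maximal special subvarieties. The sum of the degrees of these subvarieties and all their Galois conjugates is at most $c\,\delta(Z)^c$.*

The bound does not depend on the height of $Z$.

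### 1.4. Method and credits

The starting point is the idea of Ullmo and Yafaev [UY]. They measure a special subvariety $X$ by the degree of its Galois orbit, and bound this degree below using a class number and a product of local indices. Our version (§4) shows that $X$ lies in a Hecke translate of one of its conjugates, at a prime that is small compared with $\delta(X)$. We then intersect repeatedly with Hecke translates, following [Ed, EY, KY]. As in [Hu] and [Da], no equidistribution is needed.

The obstacle in [Hu] is the criterion for a subvariety to be special. It requires a Hecke element that is unbounded in $\mathrm{PGL}_r$, and the elements supplied by a purely inseparable CM field are all bounded.

We obtain unboundedness from the subvariety itself. Once a prime is polynomially large in $\deg Y$, no two monodromy-stable lattices have relative length one (Proposition 3.4). Hence the monodromy group and its conjugate by the Hecke element generate an unbounded group, even if that element is bounded.

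## 2. Background

From now on, $c\ge1$ denotes an effectively computable constant depending only on $q,r_1,\dots,r_n$. It may change at each occurrence.

A *subvariety* is closed, irreducible and defined over $k$. The degree of a closed set is the sum of the degrees of its components, so Bézout's inequality reads $\deg(V\cap W)\le\deg V\deg W$. For a prime $v$ of $A$, put $|v|=\#A/v=q^{\deg v}$. See [Go] for the basic theory of Drinfeld modules.

Comparing coefficients shows that for $a\in k$ there is a unique series in $\tau$ with constant term $a$ commuting with $\varphi_t$. Its coefficients are universal polynomials over $F$ in $a$ and the $g_j$. Thus the endomorphisms of $\varphi$ are defined over $E(\varphi)(g_1,\dots,g_r)$, and *reflex fields can only grow under specialisation*.

### 2.1. Symmetries and reciprocity

Let $\Omega$ be an algebraic closure of a finitely generated extension of $k$. A module over $\Omega$ is *constant* if it is isomorphic to one over $k$.

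For $\varphi$ over $\Omega$, let $\hat T\varphi\subset\hat V\varphi$ be its integral and rational adelic Tate modules. Put $E=E(\varphi)$. Then $\hat V\varphi$ is free of rank $s(\varphi)$ over the finite adeles $\mathbb A_E$, and $V_v\varphi=\bigoplus_{w\mid v}V_w\varphi$.

Quasi-isogenies $h:\varphi'\to\varphi$ correspond, up to isomorphism, to lattices $h\hat T\varphi'\subset\hat V\varphi$. The map $h$ is an isogeny exactly when this lattice lies in $\hat T\varphi$. Its kernel is then isomorphic to the quotient.

A *symmetry* of a tuple $(\varphi_b)$ is a pair $(\sigma,h)$, where $\sigma\in\operatorname{Aut}(\Omega)$ fixes every $E_b=E(\varphi_b)$ pointwise and the $h_b:\sigma\varphi_b\to\varphi_b$ are quasi-isogenies. Symmetries form a group under
$$(\sigma,h)(\sigma',h')=(\sigma\sigma',h\circ\sigma(h')).$$
This group acts $\mathbb A_{E_b}$-linearly on $\hat V\varphi_b$, by $h_b\circ\sigma$.

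We use the standard description of connected components ([Dr, §§5–8], [vdH]; see also [Hu]). Consider the moduli scheme over $E$ of rank $s$ Drinfeld $A_E$-modules with full level structure. Its geometric components are irreducible and form a torsor under $\mathbb A_E^\times/E^\times$. An element $g\in\mathrm{GL}_s(\mathbb A_E)$ acts on this torsor through $\det g$. The Galois group acts through the surjective reciprocity map
$$\operatorname{rec}_E:\operatorname{Aut}(k/E)\to\mathbb A_E^\times/E^\times,$$
which sends an inverse Frobenius element at $w$ to the class of a uniformiser at $w$.

**Lemma 2.1.**

(a) *Every symmetry satisfies $\det(h_b\circ\sigma)\equiv\operatorname{rec}_{E_b}(\sigma|_k)$ modulo $E_b^\times$.*

(b) *Suppose $\Omega$ is algebraic over the field generated by $k$ and the moduli of the $\varphi_b$, and has transcendence degree $\sum_b(s(\varphi_b)-1)$ over $k$. Let $\sigma_0\in\operatorname{Aut}(k)$ fix all $E_b$. Let $g_b\in\mathrm{GL}_{\mathbb A_{E_b}}(\hat V\varphi_b)$ satisfy $\det g_b\equiv\operatorname{rec}_{E_b}(\sigma_0)$. Then some symmetry has $\sigma|_k=\sigma_0$ and $h_b\circ\sigma=g_b$ for all $b$.*

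*Proof.* We may assume $\varphi_b$ is an $A_{E_b}$-module. Choose full level structures, giving an $\Omega$-point $z$ of the product of the moduli schemes. A symmetry acting by $g=(g_b)$ amounts to an equality $\sigma z=zg$. Comparing components gives (a).

For (b), extend $\sigma_0$ to some $\sigma'\in\operatorname{Aut}(\Omega)$. Then $\sigma'z$ and $zg$ are generic points of the same component over $k$. Each makes $\Omega$ an algebraic closure of its function field. So they differ by an element of $\operatorname{Aut}(\Omega/k)$. ∎

### 2.2. Other quoted theorems

**(F1) Open image.** Let $\psi$ be an $A_E$-module of rank $s$ over a finitely generated field $L_0$, with geometric endomorphism ring $A_E$. For any finite set of finite places $w$, the image of $\operatorname{Gal}_{L_0}$ in $\prod_w\mathrm{GL}_s(E_w)$ is open [P1, Theorem 0.1]. If $\psi$ is nonconstant, the image of $\operatorname{Gal}_{L_0k}$ in $\mathrm{GL}_s(E_w)$ contains an open subgroup of $\mathrm{SL}_s(E_w)$ [BP, Theorem 2.3].

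**(F2) Isogeny theorem.** Two $A_E$-modules over a finitely generated field are isogenous if their Galois representations $V_w$ are isomorphic [Tag, Tam].

**(F3) Frobenius polynomials.** Consider an $A_E$-module over a finite field $\kappa$ of $A_E$-characteristic $\mathfrak p$. The characteristic polynomial of Frobenius on $V_w$, for $w\ne\mathfrak p$, lies in $A_E[X]$ and is independent of $w$. Its constant term generates $\mathfrak p^{[\kappa:A_E/\mathfrak p]}$. Its roots all have the same absolute value above $\infty$ [Go, §4.12].

**(F4) Compact subgroups.** Let $G\subset\prod_\lambda\mathrm{PGL}_{s_\lambda}(K_\lambda)$ be compact, with open projection to each factor. Here the $K_\lambda$ are finitely many local fields of characteristic $p$, and $s_\lambda\ge2$. Then one of the following holds.

1. The closed commutator subgroup of $G$ is the image of an open subgroup of $\prod_\lambda\mathrm{SL}_{s_\lambda}(K_\lambda)$.
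2. For some $\lambda\ne\lambda'$, the two projections of $G$ are identified by an isomorphism of algebraic groups over a topological field isomorphism $K_\lambda\to K_{\lambda'}$.

This is a special case of [P2, Theorem 0.2]. The isogenies in that theorem are isomorphisms in type $A$, and an open projection cannot lie in a model over a proper closed subfield.

**(F5) Tits's theorem.** For a nonarchimedean local field $K$, every proper open subgroup of $\mathrm{SL}_s(K)$ is bounded [Pr].

## 3. Newton polygons

Let $\nu$ be a valuation on an algebraically closed field, with value group $\mathbb Q$ and trivial on $k$. For $f=\sum_jf_j\tau^j$ with $f_0\ne0$, and $\xi\in\mathbb R$, put
$$P_f(\xi)=\max_j\bigl(q^j\xi-\nu(f_j)\bigr)=\xi-\nu(f_0)+\sum_{0\ne u\in\ker f}\max\bigl(0,\xi+\nu(u)\bigr).\tag{1}$$
The second equality is the multiplicativity of the Gauss norm.

The function $P_f$ is an increasing, convex, piecewise linear bijection of $\mathbb R$. For rational $\xi$, the polynomial $f$ maps the disc $\{\nu\ge-\xi\}$ onto the disc $\{\nu\ge-P_f(\xi)\}$. Hence $P_{ff'}=P_f\circ P_{f'}$.

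For a module with $\varphi_t=t+\sum_{j=1}^rg_j\tau^j$, put
$$\mu_\nu(\varphi)=\min_{1\le j\le r}\frac{\nu(g_j)}{q^j-1}.$$
The fixed set of $P_{\varphi_t}$ is $(-\infty,\mu_\nu(\varphi)]$.

**Lemma 3.1.** *If $f:\varphi\to\psi$ is an isogeny, then $P_f(\xi)=\xi-\nu(f_0)$ for $\xi\le\mu_\nu(\varphi)$, and $\mu_\nu(\psi)=\mu_\nu(\varphi)-\nu(f_0)$.*

*Proof.* If $\mu_\nu(\varphi)=0$, then each $\varphi_a$ with $a\ne0$ has integral coefficients and unit constant term. So it has no nonzero root of positive valuation. By rescaling, every nonzero torsion point $u$ of any $\varphi$ satisfies $-\nu(u)\ge\mu_\nu(\varphi)$. The first claim now follows from (1).

The map $P_f$ conjugates $P_{\varphi_t}$ to $P_{\psi_t}$, so it matches their fixed sets. This gives the second claim. ∎

### 3.1. Degrees

**Lemma 3.2.** *Let $X\subset M$ have generic point $x=(\varphi_i)$. Let $y=(\psi_i)_{i\in I}$, with $I\subset\{1,\dots,n\}$, be a tuple of normalised modules with $\psi_i$ isogenous to $\varphi_i$. Let $Y$ be the locus of $y$ over $k$, and assume $\dim Y=\dim X$. Then*
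$$[k(x,y):k(y)]\deg Y\le c\,[k(x,y):k(x)]\deg X.$$

*Proof.* We may assume $d=\dim X>0$. Let $L$ be a finite extension of $k(x,y)$ over which the isogenies are defined. Let $\nu$ range over the discrete valuations of $L$ trivial on $k$. Write $m_\nu(x)$ for the minimum of $0$ and the valuations of the coordinates of $x$.

The space
$$R_l(x)=\{z\in L:\nu(z)\ge l\,m_\nu(x)\text{ for all }\nu\}$$
is $H^0(\mathcal O(l))$ on the normalisation in $L$ of the projective closure of $X$. Therefore
$$\dim_kR_l(x)\sim[L:k(x)]\deg X\cdot l^d/d!,$$
and likewise for $y$.

Put $b=q^{\max r_i}$. Every normalised module satisfies $b\mu_\nu\le m_\nu\le\mu_\nu\le0$. Let $a$ be the product of the constant terms of the isogenies $\varphi_i\to\psi_i$. By Lemma 3.1,
$$m_\nu(y)\ge b\sum_{i\in I}\mu_\nu(\psi_i)\ge bn\,m_\nu(x)-b\,\nu(a).$$
So $a^{bl}R_l(y)\subset R_{bnl}(x)$. Compare dimensions as $l\to\infty$. ∎

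Call $y\in M$ a *$v$-neighbour* of $x\in M$ if, in every factor, there is an isogeny from the module of $x$ to that of $y$ with kernel $A/v$.

The neighbours of $x$, together with these isogenies, are obtained by choosing a line in each $\varphi_i[v]$ and a $(q^{r_i}-1)$-th root to normalise the quotient. They therefore form a finite étale cover of $M$ over $F$, of degree at most $c|v|^c$.

Let $T_v(Y)$ be the Zariski closure of the set of $v$-neighbours of points of $Y$. Its components are the loci of the neighbours of the generic point of $Y$. Lemma 3.2 now gives:

**Corollary 3.3.** *$T_v(Y)$ has pure dimension $\dim Y$, and $\deg T_v(Y)\le c|v|^c\deg Y$.*

### 3.2. Stable lattices

The next proposition is the main new ingredient. Its proof compares the slopes of a conjugacy at the two ends of an interval, in the spirit of Mather's invariant in one-dimensional dynamics.

**Proposition 3.4.** *Let $Y\subset M$ have generic point $x$, put $K=k(x)$, and let $\varphi$ be a nonconstant entry of $x$. Suppose $|v|>c(\deg Y)^c$. Let $\Lambda\subset V_v\varphi$ be a lattice, and let $\gamma\in\mathrm{GL}_{F_v}(V_v\varphi)$ have determinant of valuation $\pm1$. Then $\Lambda$ and $\gamma\Lambda$ are not both stable under $\operatorname{Gal}_K$.*

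*Proof.* Let $r$ be the rank of $\varphi$, and put $D=\deg Y$. Choose a transcendence basis $z_1,\dots,z_d$ of $K/k$ among the coordinates of $x$, with $z_1$ a coefficient of $\varphi_t$. View $K$ as a function field in one variable over $k_1=k(z_2,\dots,z_d)$.

A coordinate $g$ that is transcendental over $k_1$ has pole divisor of degree $[K:k_1(g)]\le D$. Summing over the places $\nu'$ of $K/k_1$, we get
$$h:=-\sum_{\nu'}\deg(\nu')\,\mu_{\nu'}(\varphi)\le rD.$$

Fix a pole $\nu$ of $z_1$, with $\nu(K^\times)=\mathbb Z$, and extend it to $\overline K$. Then $\mu:=\mu_\nu(\varphi)<0$. Let $r'$ be the largest index attaining the minimum that defines $\mu$. Since $g_r=1$, we have $1\le r'<r$.

*Claim.* If $W$ is a Galois-stable $v$-primary submodule of $\varphi$ of order $|v|^e$, then $r$ divides $er'$.

The claim implies the proposition. Suppose both lattices are stable, and scale them by the same power of $v$ so that they contain $T_v\varphi$. Their quotients by $T_v\varphi$ are stable submodules whose lengths differ by one. So $r\mid r'$, which is impossible.

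To prove the claim, let $f(X)=X\prod_{0\ne u\in W}(1-X/u)$. This is an isogeny $\varphi\to\psi$ over $K$ with $f_0=1$. By Lemma 3.1, $\mu_{\nu'}(\psi)=\mu_{\nu'}(\varphi)$ at every place.

Let $\Delta$ be the leading coefficient of either $\varphi_t$ or $\psi_t$. The numbers $\nu'(\Delta)-(q^r-1)\mu_{\nu'}(\varphi)$ are nonnegative. By the product formula, their sum weighted by degrees is $(q^r-1)h$. Hence
$$\nu(\Delta)-(q^r-1)\mu\le H:=q^rrD.\tag{2}$$

Move the origin to $\mu$, by replacing each function $P$ with $\xi\mapsto P(\xi+\mu)-\mu$. Then $P_{\varphi_t},P_{\psi_t},P_f$ become increasing convex bijections $P_1,P_2,\Phi$ of $[0,\infty)$, with
$$\Phi\circ P_1=P_2\circ\Phi .$$
They have the following properties.

* Both $P_i$ have slope $q^{r'}$ on $[0,\eta]$, where $\eta=q^{-2r}$. Their initial slopes agree because they are conjugate by $\Phi$. There is no break in $(0,\eta)$, because $\mu$ and the original break points are rationals with denominators less than $q^r$.
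* Both $P_i$ have slope $q^r$ on $[H,\infty)$, by (2). All their slopes lie between $q$ and $q^r$.
* By (1), $\Phi$ has slope $|v|^e$ near $\infty$. Its slope near $0$ is the order of $\{u\in W:\nu(u)\ge-\mu\}$. This set is an $A$-submodule of $W$, so its order is $|v|^{e_1}$ for an integer $e_1$.

Take $0<\xi<\eta$ and follow its forward orbit under $P_i$. The number of iterates below $\eta$ is $-(\log_q\xi)/r'+O(1)$. The number in $[\eta,H]$ is $O(\log2D)$. At all later iterates the slope is $q^r$. Using right derivatives, for all large $l$ we obtain
$$\log_q(P_i^{\circ l})'(\xi)=lr+\frac{r-r'}{r'}\log_q\xi+O(\log 2D).\tag{3}$$
The implied constants are effective and depend only on $q$ and $r$.

Choose $\xi$ so small that $\Phi$ is linear on $[0,2\xi]$ and $\Phi(\xi)=|v|^{e_1}\xi<\eta$. Differentiate $\Phi\circ P_1^{\circ l}=P_2^{\circ l}\circ\Phi$ at $\xi$, with $l$ large. By (3),
$$e\deg v=\frac{r-r'}{r'}\,e_1\deg v+e_1\deg v+O(\log2D).$$
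Thus $|er'-e_1r|\deg v\le c\log 2D$. For $|v|>cD^c$, the integer $er'-e_1r$ must vanish. ∎

## 4. Galois orbits of special subvarieties

**Proposition 4.1.** *Let $X\subset M$ be special, with generic point $x=(\varphi_i)$, and let $B\ge2$. There are a prime $v$ and an automorphism $\sigma_0$ of $k$ fixing every $E(\varphi_i)$, such that*
$$B<|v|\le c\bigl(B+\log^2(2\delta(X))\bigr)\qquad\text{and}\qquad X\subset T_v(\sigma_0X).$$

*Proof.* Put $\delta=\delta(X)$ and $\Omega=\overline{k(x)}$. Let $N$ be the compositum of the $E(\varphi_i)$, so that $[N:F]\le c$.

Choose one index $b$ in each class of related entries, and write $E_b=E(\varphi_b)$ and $A_b=A_{E_b}$. Let $\psi_b$ be a normalised form of the quotient of $\varphi_b$ by the finite submodule $A_b\hat T\varphi_b/\hat T\varphi_b$. It is an $A_b$-module. Put $y=(\psi_b)$. The submodules just used are Galois-stable over $N(x)$, so $[N(x,y):N(x)]\le c$.

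For $i$ in the class of $b$, choose an isogeny $\beta_i:\varphi_i\to\psi_b^{(m_i)}$. Together with the $p^{m_i}$-th power map on torsion points, it identifies $\hat V\varphi_i$ with $\hat V\psi_b$. The lattice $\hat T\varphi_i$ becomes a compact open subgroup
$$\Lambda_i=\prod_v\Lambda_{i,v}\subset\hat V\psi_b .$$

Let $\mathcal K_b=\prod_v\mathcal K_{b,v}$ be the group of $\hat A_b$-linear automorphisms of $\hat T\psi_b$. Call $v$ *bad* if some $\Lambda_{i,v}$ is not stable under the corresponding $\mathcal K_{b,v}$.

Write $G_x=\operatorname{Aut}(\Omega/N(x))$ and $G_y=\operatorname{Aut}(\Omega/N(y))$.

**Step 1: $\#\operatorname{Pic}(A_b)\le c\delta$.**

The image of $G_x$ in $\operatorname{Aut}(k/N)$ is the stabiliser of $X$. The group $G_x$ preserves $\hat T\varphi_b$, so it acts with unit determinants. By Lemma 2.1(a), the stabiliser of $X$ lies in the kernel of the surjection $\operatorname{Aut}(k/E_b)\to\operatorname{Pic}(A_b)$. The bound follows.

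**Step 2: there are at most $c\log2\delta$ bad primes.**

Let $J\subset\operatorname{Aut}(k/N)$ be the common kernel of the maps to the groups $\operatorname{Pic}(A_b)$. By Step 1, it has index at most $c\delta^c$.

Fix $b$. The elements of $\mathcal K_b$ whose determinant class lies in $\operatorname{rec}_{E_b}(J)$ form a subgroup of index at most $c\delta^c$. By the definition of $J$, each of them extends to an element of $\prod_{b'}\mathcal K_{b'}$ satisfying the hypothesis of Lemma 2.1(b). That lemma applies because $X$ is special. So each is induced by a symmetry $(\sigma,h)$ of $y$ in which all the $h_{b'}$ are isomorphisms.

Isomorphisms between normalised modules are roots of unity of bounded order. Hence $G_y$, the subgroup where $h=1$, has index at most $c$ in the group of such symmetries. We conclude that
$$[\mathcal K_b:\text{image of }G_y]\le c\delta^c.\tag{4}$$

Next, the image of $G_x\cap G_y$ in $\operatorname{Aut}(k/N)$ has index at most $c$ times the number of conjugates of $X$. Also $[k(x,y):k(y)]\le c\deg X$, by Lemma 3.2. Multiplying these two bounds gives
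$$[G_y:G_x\cap G_y]\le c\delta.\tag{5}$$

For $\sigma\in G_x\cap G_y$ we have $\sigma(\beta_i)=\zeta_i(\sigma)\beta_i$, with $\zeta_i(\sigma)\in E(\varphi_i)^\times$. The character $\zeta_i$ has finite image, hence order at most $q^{r_i}$. Its kernel stabilises $\Lambda_i$.

Together with (4) and (5), this shows that the $\mathcal K_b$-orbit of $\Lambda_i$ has at most $c\delta^c$ elements. This orbit is the product of the local orbits. Each prime at which $\Lambda_{i,v}$ is not stable contributes a factor of at least $2$. Step 2 follows.

**Step 3: choice of the prime.**

A function field of genus $g\ge1$ with $Q$ constants has class number at least
$$\frac{(Q-1)(Q^{2g}+1-2gQ^g)}{2g(Q^{g+1}-1)},$$
by Riemann–Roch and Weil's bound (see [Br1]). So Step 1 gives $g(E_b)\le c\log2\delta$.

For $i$ in the class of $b$, the maximal separable subextension of $E(\varphi_i)/F$ is a Frobenius power of $E_b$, and so has the same genus. Let $\tilde N/F$ be the Galois closure of the compositum of these separable fields. Then $[\tilde N:F]\le c$, and Castelnuovo's inequality gives $g(\tilde N)\le c\log2\delta$.

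Let $l$ be a multiple of the degree over $\mathbb F_q$ of the constant field of $\tilde N$. By the effective Chebotarev theorem [FJ, Proposition 6.4.8], the number of primes of degree $l$ that split completely in $\tilde N$ is at least
$$\frac{q^l-c\,q^{l/2}\log2\delta}{l\,[\tilde N:F]} .$$
By Step 2, there is therefore a completely split prime $v$ that is not bad and lies in the required range.

**Step 4: the Hecke relation.**

Let $\sigma_0\in\operatorname{Aut}(k/F)$ be an inverse Frobenius element at a place of $k$ above $v$. It fixes $\tilde N$, and hence $N$. Let $w_b$ be the place of $E_b$ below the chosen place. Its residue field is $A/v$, because purely inseparable extensions do not enlarge finite residue fields. So $\operatorname{rec}_{E_b}(\sigma_0)$ is the class of a uniformiser $\pi_b$ at $w_b$.

In a basis of $\hat T\psi_b$, let $g_b$ be $\operatorname{diag}(\pi_b,1,\dots,1)$ at $w_b$ and the identity elsewhere. Since $|v|>2$, the $v$-component of $g_b$ is a sum of two diagonal elements of $\mathcal K_{b,v}$. Since $v$ is not bad, it follows that $g_b\Lambda_i\subset\Lambda_i$. Comparing Haar measures, the index is $|v|$.

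By Lemma 2.1(b), the tuple $(g_b)$ is induced by a symmetry $(\sigma,h)$ of $y$ with $\sigma|_k=\sigma_0$. The quasi-isogeny
$$\beta_i^{-1}\circ h_b^{(m_i)}\circ\sigma(\beta_i):\ \sigma\varphi_i\to\varphi_i$$
corresponds to the lattice $g_b\Lambda_i$. So it is an isogeny with kernel $A/v$. Thus $x$ is a $v$-neighbour of $\sigma x$, and $X\subset T_v(\sigma_0X)$. ∎

## 5. Independence of monodromy

For one factor, the next proposition is contained in [BP]. Related results are due to Duan and Fang [DF] for pairs of modules, and to Binyamini, Novikov and Saettone [BNS2] in rank two. We need different reflex fields in different factors, so we give a proof. It follows the pattern of Serre's theorem on products of elliptic curves. Step 1 adapts the trace field arguments of [BP, PR].

**Proposition 5.1.** *Let $(\varphi_b)$ be a finite family of nonconstant, pairwise unrelated modules over a finitely generated extension $L$ of $k$. Fix a prime $v$. For $\lambda=(b,w)$, with $w\mid v$ a place of $E(\varphi_b)$, put $V_\lambda=V_w\varphi_b$. Then the image $\Gamma$ of $\operatorname{Gal}_L$ in $\prod_\lambda\mathrm{GL}(V_\lambda)$ contains an open subgroup of $\prod_\lambda\mathrm{SL}(V_\lambda)$.*

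Here $V_\lambda$ is regarded as a vector space over $E(\varphi_b)_w$.

*Proof.* After an isogeny and a finite extension, each $\varphi_b$ is an $A_{E(\varphi_b)}$-module. Choose a finitely generated field of definition $L_0$ for these modules with $L_0k=L$. Let $G$ be the image of $\operatorname{Gal}_{L_0}$. Then $\Gamma$ is normal in $G$.

Suppose first that $G$ contains an open subgroup $\prod U_\lambda$ of $\prod\mathrm{SL}(V_\lambda)$. Then $\Gamma$ contains $[U_\lambda,\Gamma]$, which lies in the single factor $\lambda$. By (F1), this group contains all commutators of some open subgroup of $\mathrm{SL}(V_\lambda)$. These include all sufficiently small elementary matrices, which generate an open subgroup. So the proposition holds in this case.

Now apply (F4) to the projective image of $G$; this is allowed by (F1). In alternative 1, the closed commutator subgroup of $G$ has finite index in an open subgroup of $\prod\mathrm{SL}(V_\lambda)$. It is therefore open, and we are done.

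It remains to exclude alternative 2. By (F1), the two indices must belong to different modules $\psi,\psi'$. Write $E,E'$ for their reflex fields, $w,w'$ for the places, and $\rho,\rho'$ for the representations. These have the same dimension $s\ge2$. There are a topological isomorphism $\iota:E_w\to E'_{w'}$ and a continuous character $\chi$ such that, in suitable bases,
$$\rho'=\chi\cdot\iota(\rho),\qquad\text{or}\qquad s\ge3\ \text{ and }\ \rho'=\chi\cdot\iota(\rho)^\vee .\tag{6}$$
We show that $\psi$ and $\psi'$ are related, which is a contradiction.

Choose a normal finitely generated $\mathbb F_p$-algebra $R$ with fraction field $L_0$, containing $A_E$, $A_{E'}$ and $v^{-1}$, over which both modules have good reduction. We may localise $R$ freely. A closed point $z$ lies above primes $\mathfrak p(z)$ of $A_E$ and $\mathfrak p'(z)$ of $A_{E'}$.

By Chebotarev's theorem [Se], the points $z$ with $\operatorname{Frob}_z$ in a given nonempty, open, conjugation-invariant subset of the Galois image have positive lower Dirichlet density. We also use the following observation.

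$(*)$ Let $a\in R$ be transcendental over $\mathbb F_p$, and let $\Sigma$ be a set of closed points. Suppose that $a$ takes $O(p^{l/2})$ values on the points of $\Sigma$ with residue field $\mathbb F_{p^l}$. Then $\Sigma$ has density zero.

Indeed, Noether normalisation over $\mathbb F_p(a)$ shows that, after localising, there are $O(p^{l(\dim R-1/2)})$ such points.

For a matrix $g$ with eigenvalues $\alpha_j$, put
$$Q(g)=\prod_{j,j'}(X-\alpha_j/\alpha_{j'}).$$
By (6), $Q\circ\rho'=\iota(Q\circ\rho)$. Let $\mathcal U\subset G$ be the set where $Q\circ\rho$ has a coefficient transcendental over $\mathbb F_p$. It is open and conjugation-invariant, and it is nonempty by (F1).

**Step 1: $\iota(E)=E'$.**

The field $D=E\cap\iota^{-1}(E')$ contains the coefficients of every $Q(\rho(\operatorname{Frob}_z))$. Some of them are transcendental, so $E/D$ is finite.

Suppose $E/D$ is not purely inseparable. Then two distinct finite places $w_1,w_2$ of $E$ restrict to the same place of $D$. By density of Frobenius elements, the coefficients of $(Q(\rho_{w_1}(g)),Q(\rho_{w_2}(g)))$ lie, for every $g$, in the diagonally embedded completion of $D$. So $\rho_{w_1}(g)=1$ forces $\rho_{w_2}(g)$ to have a single eigenvalue. This contradicts (F1).

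Hence $D=E^{p^j}$ for some $j\ge0$. By symmetry, $\iota(D)=E'^{\,p^{j'}}$ for some $j'\ge0$. Their closures have indices $p^j$ in $E_w$ and $p^{j'}$ in $E'_{w'}$, as subfields. So $j=j'$, and taking $p^j$-th roots gives $\iota(E)=E'$.

**Step 2: on $E\subset k$, the map $\iota$ is a power of Frobenius.**

Suppose $\operatorname{Frob}_z\in\mathcal U$. By (F3), a transcendental coefficient of $Q(\rho(\operatorname{Frob}_z))$ has its only pole at $\mathfrak p(z)$. Its image under $\iota$ has its only pole at $\mathfrak p'(z)$. So $\iota$ carries the place $\mathfrak p(z)$ to $\mathfrak p'(z)$.

Fix a nonconstant $a\in E$, and localise so that $a,\iota a\in R$. For $z$ as above, $a(z)$ and $(\iota a)(z)$ are then conjugate over $\mathbb F_p$. If $z$ has residue field $\mathbb F_{p^l}$, one of the functions
$$\iota a-a^{p^m},\qquad a-(\iota a)^{p^m}\qquad(0\le m\le l/2)$$
therefore vanishes at $z$.

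If such a function is nonzero, it has $O(p^m)$ zeros on the curve with function field $EE'$. By $(*)$ and Chebotarev's theorem, one of the functions must vanish identically. So $\iota a=a^{p^{m(a)}}$ for some $m(a)\in\mathbb Z$.

If $a,a'$ have linearly independent divisors, the equation $\iota(aa')=\iota a\cdot\iota a'$ gives $m(a)=m(a')$. Comparing with a third element shows that $m(a)=m$ is constant. Since the nonconstant elements generate $E^\times$, we get $\iota a=a^{p^m}$ for all $a\in E$.

**Step 3: the isogeny.**

By symmetry assume $m\ge0$, and replace $\psi$ by $\psi^{(m)}$. This replaces $\rho$ by $\iota(\rho)$. So now $E=E'$, $w=w'$ and $\iota=\mathrm{id}$.

In the second case of (6), we have $\chi^s=\det\rho\cdot\det\rho'$. By $(*)$, the points $z$ whose residue field is larger than $A_E/\mathfrak p(z)$ have density zero. So there is a point $z$ with residue field $A_E/\mathfrak p(z)$ and $\operatorname{tr}\rho'(\operatorname{Frob}_z)\ne0$. Taking traces in (6) gives $\chi(\operatorname{Frob}_z)\in E$. By (F3), its $s$-th power generates $\mathfrak p(z)^2$. This is impossible for $s\ge3$.

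In the first case of (6), we have $\chi^s=\det\rho'/\det\rho$. By (F3), this takes values in the finite group $A_E^\times$ on Frobenius elements, and hence everywhere. So $\chi$ has finite order, and $\rho\cong\rho'$ over a finite extension. By (F2) the modules are isogenous. Thus the original modules were related. ∎

## 6. A criterion for being special

**Theorem 6.1.** *Let $Y\subset M$ be a subvariety that contains a special subvariety, and let $x=(\varphi_i)$ be its generic point. Let $\sigma_0\in\operatorname{Aut}(k)$ fix every $E(\varphi_i)$. If*
$$|v|>c(\deg Y)^c\qquad\text{and}\qquad Y\subset T_v(\sigma_0Y),$$
*then $Y$ is special.*

*Proof.* A constant entry of $x$ is also a constant entry on the special subvariety. By the definition of "special", it is CM.

Choose one index $b$ in each class of nonconstant entries, and put $E_b=E(\varphi_b)$ and $s_b=s(\varphi_b)$. We must show that
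$$\dim Y\ge\sum_b(s_b-1).$$

**Step 1: an unbounded group of symmetries.**

Put $\Omega=\overline{k(x)}$. By Corollary 3.3, $Y$ is a component of $T_v(\sigma_0Y)$. So $x$ is a $v$-neighbour of a generic point $x'\in M(\Omega)$ of $\sigma_0Y$. Extend $\sigma_0$ to $\sigma\in\operatorname{Aut}(\Omega)$ with $\sigma x=x'$.

The isogenies $f_b:\sigma\varphi_b\to\varphi_b$ give a symmetry $\gamma=(\sigma,f)$ of $(\varphi_b)$. It preserves $T_{v'}\varphi_b$ for $v'\ne v$. Its $F_v$-determinant on $V_v\varphi_b$ has valuation $1$.

Regard $\Pi=\operatorname{Aut}(\Omega/k(x))$ as a group of symmetries, with $h=1$. Let $\mathcal H$ be the group generated by $\Pi$ and $\gamma\Pi\gamma^{-1}$. Its elements fix $k$ and preserve $T_{v'}\varphi_b$ for $v'\ne v$.

Let $H$ be the image of $\mathcal H$ in $\prod_\lambda\mathrm{GL}(V_\lambda)$, with notation as in Proposition 5.1. All determinants of elements of $H$ are units.

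For every $b$, the group $H$ is unbounded on $V_v\varphi_b$. Otherwise it would stabilise a lattice $\Lambda$. Then $\Pi$ would stabilise both $\Lambda$ and $\gamma^{-1}\Lambda$, contrary to Proposition 3.4. So we can choose $\lambda_b=(b,w_b)$ such that the image $H_b$ of $H$ in $\mathrm{GL}(V_{\lambda_b})$ is unbounded.

**Step 2: $H$ contains each factor $\mathrm{SL}(V_{\lambda_b})$.**

By Proposition 5.1, $H$ contains a product $\prod U_\lambda$ of open subgroups of the $\mathrm{SL}(V_\lambda)$. So $U=H\cap\mathrm{SL}(V_{\lambda_b})$ is open in $\mathrm{SL}(V_{\lambda_b})$. It is normalised by $H_b$.

Suppose $U$ is bounded. Its span over the valuation ring is then a lattice in $\operatorname{End}(V_{\lambda_b})$, stable under conjugation by $H_b$. So $H_b$ is bounded modulo scalars. As its determinants are units, $H_b$ is bounded, a contradiction. Hence $U=\mathrm{SL}(V_{\lambda_b})$, by (F5).

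**Step 3: the dimension of $Y$.**

This step is the density argument for Hecke orbits of [Br3, Hu]. Embed $\Omega$ in $\mathbb C_\infty$ over $k$. Let $L_b\subset\mathbb C_\infty$ be the period lattice of $\varphi_b$, so that $\hat T\varphi_b=L_b\otimes\hat A$. Let $Y'$ be the closure of the image of $Y$ in $\prod_b\overline M_{r_b}$.

Let $\Delta_b$ be the group of those $g\in\mathrm{SL}_{E_b}(E_bL_b)\cong\mathrm{SL}_{s_b}(E_b)$ that satisfy:

* $g$ preserves $T_{v'}\varphi_b$ for all $v'\ne v$;
* $g\in U_{(b,w)}$ for all $w\mid v$ with $w\ne w_b$.

There is no condition at $w_b$. So by strong approximation, $\Delta_b$ is dense in $\mathrm{SL}_{s_b}(E_{b,\infty})$.

Let $(g_b)\in\prod_b\Delta_b$. By Step 2, its component at $v$ is induced by some $(\sigma_1,h)\in\mathcal H$. Then $h_b\hat T(\sigma_1\varphi_b)=g_b\hat T\varphi_b$, so $\sigma_1\varphi_b$ is isomorphic to the module with period lattice $g_bL_b$. Since $\sigma_1$ fixes $k$, the point $\sigma_1x$ lies on $Y$. Hence the lattices $(g_bL_b)$ define a point of $Y'$.

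Let $\mathcal D_b\subset\mathbb P^{s_b-1}(\mathbb C_\infty)$ be Drinfeld's domain of injective $E_{b,\infty}$-linear maps $L_b\otimes_AF_\infty\to\mathbb C_\infty$, taken up to scalars. Let $\omega_b^0$ be the point given by the inclusion of $L_b$. The map
$$j:\prod_b\mathcal D_b\to\prod_b\overline M_{r_b},\qquad(\omega_b)\mapsto(\omega_b(L_b)),$$
is rigid analytic and has countable fibres.

Let $\Theta$ be a regular function vanishing on $Y'$. The function $g\mapsto\Theta(j(\omega^0\circ g))$ is given by a convergent power series on a small polydisc about the identity in $\prod_b\mathrm{SL}_{s_b}(\mathbb C_\infty)$. By the density of the $\Delta_b$, it vanishes at all points of the polydisc whose coordinates lie in the respective fields $E_{b,\infty}$. These fields are not discrete, so the series is zero.

The orbit map $g\mapsto\omega^0\circ g$ is smooth. Therefore $j$ maps a polydisc of dimension $\sum_b(s_b-1)$ into $Y'$. Its fibres are countable, hence of dimension zero. Thus
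$$\dim Y\ge\dim Y'\ge\sum_b(s_b-1).\qquad∎$$

## 7. Proofs of the main theorems

### Proof of Theorem B

For a finite $\operatorname{Aut}(k/F)$-stable set $\mathcal Y$ of subvarieties of $M$, let $\deg\mathcal Y$ be the sum of their degrees. Let $\mathcal Y[v]$ be the set of irreducible components of all the intersections $Y\cap T_v(Y')$ with $Y,Y'\in\mathcal Y$. This set is again Galois-stable. By Bézout's inequality and Corollary 3.3,
$$\deg\mathcal Y[v]\le c|v|^c(\deg\mathcal Y)^2.\tag{7}$$

Let $\mathcal Y_0$ be the Galois orbit of $Z$, and let $X$ be a maximal special subvariety of $Z$. We construct primes $v_j$, sets $\mathcal Y_{j+1}=\mathcal Y_j[v_j]$, and a chain
$$Z=Y_0\supsetneq Y_1\supsetneq\dots\supsetneq Y_l=X,\qquad Y_j\in\mathcal Y_j .$$

Suppose $Y_j\supsetneq X$ has been constructed. By the maximality of $X$, it is not special. Apply Proposition 4.1 to $X$, taking for $B$ the threshold of Theorem 6.1 for $Y_j$. We obtain $v_j$ and $\sigma_j$ with
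$$X\subset T_{v_j}(\sigma_jX)\subset T_{v_j}(\sigma_jY_j)$$
and
$$|v_j|\le c\bigl((\deg\mathcal Y_j)^c+\log^2(2\delta(X))\bigr).\tag{8}$$

The reflex fields of $Y_j$ are contained in those of $X$, so $\sigma_j$ fixes them. By Theorem 6.1, $Y_j\not\subset T_{v_j}(\sigma_jY_j)$. Let $Y_{j+1}$ be a component of $Y_j\cap T_{v_j}(\sigma_jY_j)$ that contains $X$. Its dimension is smaller than that of $Y_j$. So the chain reaches $X$ after $l\le\dim M$ steps.

By (7), (8) and induction,
$$\deg\mathcal Y_j\le c\bigl(\delta(Z)\log2\delta(X)\bigr)^c\qquad(0\le j\le l).$$
The set $\mathcal Y_l$ contains all conjugates of $X$, so $\delta(X)\le\deg\mathcal Y_l$. It follows that $\delta(X)\le c\,\delta(Z)^c$. Substituting back, every $|v_j|$ is at most $c\,\delta(Z)^c$.

Thus every maximal special subvariety of $Z$, with all its conjugates, belongs to one of the sets
$$\mathcal Y_0[v_0]\cdots[v_{l-1}],\qquad l\le\dim M,\quad|v_j|\le c\,\delta(Z)^c .$$
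There are at most $c\,\delta(Z)^c$ such sets. By (7), each has degree at most $c\,\delta(Z)^c$. This proves the bound.

The constants arise only from the explicit estimates in §§3, 4 and 7. The theorems (F1)–(F5) are used qualitatively and contribute no constants. So $c$ is effective. ∎

### Proof of Theorem A

After conjugating the levels, we may assume they lie in the groups $\mathrm{GL}_r(\hat A_0)$. Forgetting level structures and restricting to $A=\mathbb F_q[t]\subset A_0$ gives a morphism
$$\pi:S_k\to\prod_i\overline M_{r_i}$$
for suitable ranks $r_i$. It is quasi-finite, because an endomorphism is determined by its constant term.

Suppose that an irreducible closed $Z\subset S_{\mathbb C_\infty}$ has a dense set of CM points. CM points are defined over $k$, so $Z$ is too. Choose a subvariety $Z'\subset M$ that maps onto the closure of $\pi(Z)$. This map is finite, so CM points are dense in $Z'$.

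Each CM point of $Z'$ lies in a maximal special subvariety of $Z'$. By Theorem B there are finitely many of these, so $Z'$ is one of them. The varieties $Z$ and $Z'$ have the same dimension and isomorphic generic tuples. Hence $Z$ is special.

Conversely, let $Z$ be special. For each class of entries of its generic point, choose an $A_{E_b}$-module in that class, with a level structure. These modules give the generic point of a product $P$ of components of Drinfeld modular varieties.

By spreading out, there is an irreducible variety $U$ with dominant, generically finite maps to $Z$ and to $P$, over which all the isogenies and twists are defined. CM points are dense in $P$ by [Br3]. Their preimages are dense in $U$, and they map to CM points of $Z$. So CM points are dense in $Z$. ∎
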